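\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{co}[thm]{Corollary}
\newtheorem{de}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\ba}{\mathbf a}

\title[The Wiener criterion in the critical dimension]{The Wiener criterion for nonlinear equations and systems of any order in the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the regular boundary points for quasilinear elliptic equations of order $2m$ with $p$-growth and measurable coefficients in the critical dimension $n=mp$. A boundary point of an arbitrary bounded open set is regular if and only if the Wiener integral of the $(m,p)$-capacity diverges there. The criterion also holds for a class of systems containing the $n$-Laplace system. We obtain a capacitary modulus of continuity whose constants do not depend on the open set. As an application, the irregular points form a set of capacity zero.

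\medskip

\noindent
{\bf AMS Classification Numbers}: 31B15, 31C45, 35J40, 35J67, 35J92
\end{abstract}

\maketitle

\section{Introduction}
Fix integers $1\le m<n$ and $N\ge1$, set
\[p=\frac nm,\qquad p'=\frac{p}{p-1},\]
and let $\Omega$ be any bounded open subset of $\R^n$. Let $L=\sum_{|\alpha|=m}a_\alpha\partial^\alpha$ have constant coefficients $a_\alpha\in\R^J$, with $\sum a_\alpha\zeta^\alpha\ne0$ for $\zeta\in\R^n\setminus\{0\}$. We let $L$ act on each component of a map $u$ into $\R^N$, so that $Lu$ is an $N\times J$ matrix. Let $A:\R^n\times\R^{N\times J}\to\R^{N\times J}$ be measurable in the first variable and continuous in the second. Assume that, for constants $0<\lambda\le\Lambda$,
\begin{align}
&A(x,\xi)\cdot\xi\ge\lambda|\xi|^p,\qquad |A(x,\xi)|\le\Lambda|\xi|^{p-1};\label{A1}\\
&A(x,\xi)\cdot Q\xi\ge0\quad\text{for all symmetric positive semidefinite }Q\in\R^{N\times N};\label{A2}\\
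&(A(x,\xi)-A(x,\xi'))\cdot(\xi-\xi')\ge0.\label{A3}
\end{align}
For a single equation, that is for $N=1$, condition \eqref{A2} follows from \eqref{A1}. Given $\psi\in C^m(\R^n;\R^N)$ and $f\in L^\infty(\Omega;\R^N)$, the Dirichlet problem asks for $u$ such that
\begin{equation}\label{DP}
u-\psi\in W_0^{m,p}(\Omega;\R^N),\qquad
\int_\Omega A(x,Lu)\cdot L\varphi=\int_\Omega f\cdot\varphi\quad\text{for all }\varphi\in W_0^{m,p}(\Omega;\R^N).
\end{equation}
Solutions exist by the Browder--Minty theorem \cite{Lions}, and this is our only use of \eqref{A3}. We say that $u$ \emph{attains its boundary value} at $x_0\in\partial\Omega$ if
\[\lim_{r\to0}\|u-\psi(x_0)\|_{L^\infty(\Omega\cap B(x_0,r))}=0,\]
and we call $x_0$ \emph{regular} if this happens for every solution and all data.

A basic problem of potential theory is to decide, from the size of the complement of $\Omega$, which points are regular. Wiener \cite{Wiener} solved it for the Laplacian, and Littman, Stampacchia, and Weinberger \cite{LSW} for linear equations of second order with measurable coefficients. For a single quasilinear equation of second order, sufficiency of the Wiener condition is due to Maz'ya \cite{Mazya70} and to Gariepy and Ziemer \cite{GZ}. Necessity is due to Lindqvist and Martio \cite{LM} for $p>n-1$ and to Kilpel\"ainen and Mal\'y \cite{KM} in general. These proofs depend on truncation and on the weak Harnack inequality, which are lost for higher order equations. For linear equations with constant coefficients, Maz'ya \cite{Mazya02} proved the following. Here $C_{m,p}$ is the Bessel capacity associated with $W^{m,p}(\R^n)$.

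\begin{thm}[Maz'ya]\label{t:mazya}
Let $n=2m$, and let $P$ be a homogeneous elliptic operator of order $2m$ with constant real coefficients. For $x_0\in\partial\Omega$, these two statements are equivalent:
\begin{enumerate}[label=\textnormal{(\arabic*)}]
\item for each $f\in C_c^\infty(\Omega)$, the solution $u\in W_0^{m,2}(\Omega)$ of $Pu=f$ tends to $0$ at $x_0$;
\item $\int_0^1C_{m,2}(B(x_0,r)\setminus\Omega)\,dr/r=\infty$.
\end{enumerate}
\end{thm}

The same paper treats $(-\Delta)^m$ for $n=2m+1,2m+2$, and $\Delta^2$ for $n=7$. Mayboroda and Maz'ya \cite{MM} later found Wiener tests for the continuity of derivatives of polyharmonic functions. Their methods use weighted integral identities for an operator with constant coefficients. Above the critical dimension there is no general criterion of this kind: Li \cite{Li} recently showed that the Wiener condition does not imply regularity for $(-\Delta)^m$ when $m=2$, $n\ge9$, or $m\ge3$, $n\ge2m+3$. Below it, when $n<mp$, all points are regular by the Sobolev embedding theorem.

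In the critical dimension $n=mp$, boundedness of solutions of nonlinear higher order equations goes back to Frehse \cite{Frehse}, and interior H\"older continuity to Widman \cite{Widman}. For the $p$-Laplace system, Kuusi and Mingione \cite{KuMi} proved interior potential estimates. As far as we know, the characterization of regular points for \eqref{DP} has remained open for $m\ge2$, whether the equation is nonlinear or is linear with measurable coefficients, and also for the $n$-Laplace system with $n\ge 3$. We settle this problem. Our hypotheses cover:
\begin{enumerate}
\item linear equations of order $2m$ in $\R^{2m}$ whose coefficient matrix is measurable, bounded, and uniformly positive;
\item the equation $\operatorname{div}^m(|\nabla^mu|^{p-2}\nabla^mu)=f$ with $mp=n$;
\item the $p$-biharmonic equation $\Delta(|\Delta u|^{p-2}\Delta u)=f$ with $2p=n\ge3$;
\item the system $\operatorname{div}(a(x)|\nabla u|^{n-2}\nabla u)=f$, with $a$ measurable and $\lambda\le a\le\Lambda$.
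\end{enumerate}

The notation $X\lesssim Y$ means $X\le CY$, where $C$ depends only on $n,m,N,L,\lambda,\Lambda$. All named constants have the same dependence unless we say otherwise. For $y\in\R^n$ and $r>0$, define the relative capacity
\begin{equation}\label{cap}
\gamma(y,r)=\inf\Big\{\int|\nabla^m\phi|^p:\ \phi\in C_c^\infty(B(y,2r)),\ \phi=1\text{ near }\overline{B(y,r)}\setminus\Omega\Big\}.
\end{equation}
It is upper semicontinuous in $r$. Since $mp=n$, it is invariant under dilations and $\gamma\lesssim1$.

Our main theorem reads:

\begin{thm}\label{t:main}
Assume \eqref{A1}--\eqref{A3} and let $x_0\in\partial\Omega$. These four statements are equivalent:
\begin{enumerate}[label=\textnormal{(\arabic*)}]
\item $\displaystyle\int_0^1\gamma(x_0,r)^{\frac1{p-1}}\,\frac{dr}r=\infty$;
\item $x_0$ is regular;
\item every solution with $\psi=0$ and $f\in C_c^\infty(\Omega;\R^N)$ attains its boundary value at $x_0$;
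\item every solution with $f=0$ and $\psi\in C_c^\infty(\R^n;\R^N)$ attains its boundary value at $x_0$.
\end{enumerate}
\end{thm}

In particular, the set of regular points does not depend on $A$, $L$, or $N$. Sufficiency comes from a quantitative estimate, of the form known for second order equations from \cite{Mazya70}:

\begin{thm}\label{t:main1}
Assume \eqref{A1} and \eqref{A2}, and let $u$ solve \eqref{DP}. Set $R=\operatorname{diam}\Omega$ and
$G=R^m\|L\psi\|_{L^\infty(\Omega)}+(R^n\|f\|_{L^\infty(\Omega)})^{1/(p-1)}$. There is $c>0$ such that, for $x_0\in\overline\Omega$ and $0<r\le R$,
\begin{equation}\label{modulus}
\|u-\psi\|_{L^\infty(\Omega\cap B(x_0,r))}\lesssim G\exp\Big(-c\int_r^R\gamma(x_0,t)^{\frac1{p-1}}\,\frac{dt}t\Big).
\end{equation}
\end{thm}

We follow the means of $u-\psi$ over concentric annuli, and we group the scales into blocks over which the energy is halved. The key estimate says that the size of the mean drops across a block by an amount comparable to the Wiener integral over that block. The error is a positive power of the energy, so the errors form a geometric series. To prove this we test the equation with compositions $F(u-\psi)$. When $n=mp$, the higher order terms in the chain rule are of higher order in the energy, so that at small energy the equation behaves like one of second order.

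The use of the critical Sobolev inequality to control such terms goes back to \cite{Frehse}, and Lemma \ref{l:length} is a variant of the hole-filling argument of \cite{Widman}. Sign conditions like \eqref{A2}, and the test functions that go with them, are familiar for second order systems; see \cite{DHM,Landes}.

Section 2 collects inequalities for Sobolev functions on annuli. Section 3 puts the equation in a homogeneous form and introduces the energy blocks. Section 4 estimates the drop of the mean across one block. Theorems \ref{t:main1} and \ref{t:main} are proved in Sections 5 and 6. Section 7 gives the application to the size of the irregular set, and Section 8 lists what we leave open.

\section{Sobolev functions on annuli}
We fix a center $y\in\R^n$ and take it as the origin. For $s\in\R$, set
\[B_s=B(0,e^{-s}),\qquad S_s=B_s\setminus\overline{B_{s+1}},\qquad \omega_s(x)=\min\{1,e^{-s}/|x|\},\qquad\Gamma(s)=\gamma(0,e^{-s}/2).\]
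Choose $\eta\in C_c^\infty(B(0,1))$ with $0\le\eta\le1$ and $\eta=1$ on $B(0,2/3)$, and set $\eta_s(x)=\eta(e^sx)$. The derivatives of $\eta_s$ are supported in $S_s$, and $|\nabla^k\eta_s|\lesssim|x|^{-k}$ for $k\le m$. We write $\langle h\rangle_U$ for the average of $h$ over $U$.

\subsection{Means and energies}
\begin{de}
For a compactly supported $w\in W^{m,p}(\R^n)$, scalar or vector valued, set
\[\mu_w(s)=\langle w\rangle_{S_s},\qquad E_w(s)=\int_{\R^n}\omega_s|Lw|^p,\qquad
\tau_w(s)^p=\sum_{k=1}^m\int_{S_s}|\nabla^kw|^p|x|^{kp-n}.\]
\end{de}

\begin{lem}\label{l:sob}
For $s\le t$ and $1\le k\le m$,
\begin{gather}
\int_{B_s}|\nabla^kw|^p|x|^{kp-n}+\|\nabla^kw\|^p_{L^{n/k}(B_s)}\lesssim E_w(s),\label{hardy}\\
\tau_w(s)^p+\int_s^\infty\tau_w(\sigma)^p\,d\sigma\lesssim E_w(s),\label{tau}\\
\langle|w-\mu_w(s)|^p\rangle_{S_s}\lesssim\tau_w(s)^p,\qquad\langle|w-\mu_w(s)|^p\rangle_{B_s}\lesssim E_w(s),\label{poin}\\
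|\mu_w(t)-\mu_w(s)|\lesssim(t-s)^{1/p'}E_w(s)^{1/p}.\label{drift}
\end{gather}
\end{lem}

\begin{proof}
By density we may assume $w\in C_c^\infty$. Since the symbol of $L$ does not vanish, $\nabla^mw$ is obtained from $Lw$ by a Fourier multiplier that is homogeneous of degree $0$ and smooth away from the origin. The weights $\omega_s$ belong to the Muckenhoupt class $A_1$ uniformly in $s$, because $n\ge2$. The weighted Calder\'on--Zygmund inequality \cite{CF} gives $\int\omega_s|\nabla^mw|^p\lesssim E_w(s)$.

For $1\le k<m$, the function $V(r)=r^{kp}\min\{1,e^{-s}/r\}$ satisfies $rV'\ge(p-1)V$. If $h(r)$ is the restriction of $\nabla^kw$ to a ray from the origin, then
\[(p-1)\int_0^\infty|h|^pV\,\frac{dr}r\le\int_0^\infty|h|^pV'\,dr\le p\int_0^\infty|h|^{p-1}|rh'|V\,\frac{dr}r.\]
H\"older's inequality and integration over the rays yield
\[\int\omega_s|\nabla^kw|^p|x|^{kp-n}\lesssim\int\omega_s|\nabla^{k+1}w|^p|x|^{(k+1)p-n}.\]
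Downward induction on $k$ bounds the first term in \eqref{hardy}. The second is then bounded by the Sobolev inequality
\[\|\nabla^kw\|_{L^{n/k}(B_s)}\lesssim\sum_{j=k}^me^{(m-j)s}\|\nabla^jw\|_{L^p(B_s)},\]
since $e^{(m-j)ps}\le|x|^{jp-n}$ on $B_s$. Estimate \eqref{tau} follows from \eqref{hardy} by Fubini's theorem, and \eqref{poin} follows from the Poincar\'e inequality. Finally, $\mu_w(s)=\langle w(e^{-s}\,\cdot)\rangle_{S_0}$, so $|\mu_w'|\lesssim\tau_w$. Now \eqref{drift} follows from \eqref{tau}.
\end{proof}

\subsection{The chain rule at small energy}
For a smooth map $F$ on $\R^N$, set $[F]=\sum_{l=1}^m\|D^lF\|_\infty$.

\begin{lem}\label{l:chain}
Let $v\in W_0^{m,p}(\Omega;\R^N)$, extended by zero. Suppose that $E_v(s)\le1$ and $[F]<\infty$. Then $\eta_sF(v)\in W^{m,p}(\R^n)$ and
\begin{equation}\label{chain}
L(\eta_sF(v))=\eta_sDF(v)Lv+F(\mu_v(s))\otimes L\eta_s+\mathcal R_1+\mathcal R_2,
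\end{equation}
where $\mathcal R_1$ is supported in $B_s$, $\mathcal R_2$ is supported in $S_s$, and
\[\|\mathcal R_1\|_p\lesssim[F]\,E_v(s)^{2/p},\qquad\|\mathcal R_2\|_p\lesssim[F]\,\tau_v(s).\]
If $F$ is linear, then $\mathcal R_1=0$. If $F(0)=0$, then $\eta_sF(v)\in W_0^{m,p}(\Omega)$.
\end{lem}

\begin{proof}
For $1\le k\le m$ we have $\nabla^k(F(v))=DF(v)\nabla^kv+P_k$, where $P_k$ is a sum of terms
\[D^lF(v)(\nabla^{k_1}v,\dots,\nabla^{k_l}v),\qquad l\ge2,\quad k_i\ge1,\quad k_1+\dots+k_l=k.\]
To justify this, take $v_j\in C_c^\infty(\Omega)$ converging to $v$ in $W^{m,p}$ and almost everywhere. Then $\nabla^kv_j\to\nabla^kv$ in $L^{n/k}$, so each term of the formula converges in $L^{n/k}$. Thus $\eta_sF(v_j)\to\eta_sF(v)$ in $W^{m,p}$, which also proves the last assertion.

By H\"older's inequality and \eqref{hardy}, $\|P_k\|_{L^{n/k}(B_s)}\lesssim[F]E_v(s)^{2/p}$. Expand $L(\eta_sF(v))$ by the Leibniz rule, and let $\mathcal R_1$ collect the products of $\nabla^{m-k}\eta_s$ with $P_k$. Its bound follows from $\|\nabla^{m-k}\eta_s\|_{n/(m-k)}\lesssim1$. The remainder $\mathcal R_2$ consists of $(F(v)-F(\mu_v(s)))\otimes L\eta_s$ and of the products of $\nabla^{m-k}\eta_s$ with $DF(v)\nabla^kv$ for $1\le k<m$. These are bounded by \eqref{poin} and the definition of $\tau_v$.
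\end{proof}

\subsection{Capacity}
The next lemma is a form of Maz'ya's capacitary Poincar\'e inequality \cite{MazyaBook}.

\begin{lem}\label{l:cap}
If $v\in W_0^{m,p}(\Omega;\R^N)$, then $|\mu_v(s)|^p\,\Gamma(s)\lesssim E_v(s)$.
\end{lem}

\begin{proof}
We may assume that $v\in C_c^\infty(\Omega)$ and that $z=\mu_v(s)\ne0$. The function $\phi=|z|^{-2}\eta_s\,z\cdot(z-v)$ competes in the infimum defining $\Gamma(s)$. By \eqref{hardy} and \eqref{poin}, $\|\nabla^m\phi\|_p^p\lesssim|z|^{-p}E_v(s)$.
\end{proof}

\section{Energy blocks}
\subsection{A homogeneous form of the equation}
Set $\beta=\min\{1,p-1\}$. The constant $\Lambda_1$ below is fixed in Lemma \ref{l:gsol}.

\begin{de}\label{d:gsol}
Let $B$ be a ball and $g\ge0$ a number. A map $v\in W_0^{m,p}(\Omega;\R^N)$ is a $g$-solution in $B$ if there is a measurable $\ba:B\to\R^{N\times J}$ such that:
\begin{enumerate}[label=\textnormal{(\arabic*)}]
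\item $|\ba|\le\Lambda_1(|Lv|+g)^{p-1}$;
\item $\ba\cdot QLv\ge\lambda q|Lv|^p-\Lambda_1|Q|\,g^\beta(|Lv|+g)^{p-\beta}$ for every symmetric matrix $Q$ with least eigenvalue $q\ge0$;
\item $\int\ba\cdot L\varphi=0$ for every $\varphi\in W_0^{m,p}(\Omega;\R^N)$ with compact support in $B$.
\end{enumerate}
\end{de}

If $v$ is a $g$-solution and $t>0$, then $tv$ is a $tg$-solution, with the field $t^{p-1}\ba$.

\begin{lem}\label{l:gsol}
There is $\Lambda_1$ with the following property. If $u$ solves \eqref{DP}, $B$ has radius at most $1$, and
$g\ge\|L\psi\|_{L^\infty(B\cap\Omega)}+\|f\|_{L^\infty(B\cap\Omega)}^{1/(p-1)}$,
then $v=u-\psi$ is a $g$-solution in $B$.
\end{lem}

\begin{proof}
Since $m<n$ and the symbol of $L$ does not vanish, a compactly supported $\varphi$ is the convolution of $L\varphi$ with a kernel bounded by $C|x|^{m-n}$. Hence $\int_{B\cap\Omega}f\cdot\varphi=\int h\cdot L\varphi$ for a field $h$ with $|h|\lesssim g^{p-1}$. Set $\ba=A(x,Lu)-h$ in $\Omega$ and $\ba=0$ elsewhere. Both $Lv$ and $L\varphi$ vanish almost everywhere outside $\Omega$, so (1) and (3) hold. In $B\cap\Omega$, apply \eqref{A2} to $Q-qI$ and use \eqref{A1}:
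\[A(x,Lu)\cdot QLu\ge\lambda q|Lu|^p\ge\lambda q\big(|Lv|^p-pg|Lv|^{p-1}\big).\]
Moreover, $|A(x,Lu)\cdot QL\psi|\lesssim|Q|g(|Lv|+g)^{p-1}$ and $|h\cdot QLv|\lesssim|Q|g^{p-1}|Lv|$. This gives (2).
\end{proof}

\subsection{Blocks and flux}
Let $s_0\ge0$, and let $v\ne0$ be a $g$-solution in $B_{s_0}$. Write $\mu=\mu_v$ and $\tau=\tau_v$, and set
\[\E(s)=E_v(s)+g^pe^{-s},\qquad M(s)=|\mu(s)|+\E(s)^{1/p}.\]
The function $\E$ is positive, continuous, nonincreasing, and tends to $0$. From the definition of $\omega_s$,
\begin{equation}\label{slow}
e^{-t}\E(s)\le\E(s+t)\le\int_{B_s}|Lv|^p+e^{-t}\E(s)\qquad\text{for }t\ge0.
\end{equation}

\begin{de}
The block starting at $s_0$ is the interval $[s_0,s_1]$, where $s_1$ is the first point at which $\E(s_1)=\E(s_0)/2$.
\end{de}

\emph{Until the end of Section 4 we normalize $M(s_0)=1$}, and we set
\[\epsilon=\E(s_0)^{1/p},\qquad K=s_1-s_0,\qquad T=K\epsilon^{p'},\qquad W=\int_{s_0}^{s_1}\Gamma(s)^{\frac1{p-1}}\,ds.\]
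Then $0<\epsilon\le1$, $|\mu(s_0)|=1-\epsilon$, and $K\ge\log2$ by \eqref{slow}. For $s\ge s_0$, define the flux and an error function by
\[\Psi(s)=-\int\ba\,L\eta_s\in\R^N,\qquad\theta(s)=\epsilon^{-p}\tau(s)^p+e^{-\beta(s-s_0)/p}.\]
By \eqref{tau},
\begin{equation}\label{theta}
\theta(s)\lesssim1\qquad\text{and}\qquad\int_{s_0}^\infty\theta(s)\,ds\lesssim1.
\end{equation}
We have $\int_{B_s}|Lv|^p\le\epsilon^p$ and $\int_{B_s}g^p\lesssim\epsilon^pe^{s_0-s}\le\epsilon^p\theta(s)$. Therefore
\begin{equation}\label{sizes}
\int_{B_s}|\ba|^{p'}\lesssim\epsilon^p,\qquad\int_{S_s}|\ba|^{p'}+\int_{B_s}g^\beta(|Lv|+g)^{p-\beta}\lesssim\epsilon^p\theta(s).
\end{equation}

\begin{lem}\label{l:test}
Let $F:\R^N\to\R^N$ satisfy $F(0)=0$ and $[F]<\infty$. For $s\ge s_0$,
\begin{equation}\label{test1}
\Big|\int\eta_s\,\ba\cdot DF(v)Lv-F(\mu(s))\cdot\Psi(s)\Big|\lesssim[F]\,\epsilon^p(\theta(s)+\epsilon).
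\end{equation}
If each $DF(z)$ is symmetric with least eigenvalue $q(z)\ge0$, then
\begin{equation}\label{test2}
\lambda\int\eta_s\,q(v)|Lv|^p\le F(\mu(s))\cdot\Psi(s)+C[F]\,\epsilon^p(\theta(s)+\epsilon).
\end{equation}
For linear $F$, both estimates hold with $\theta(s)$ in place of $\theta(s)+\epsilon$.
\end{lem}

\begin{proof}
Test with $\eta_sF(v)$ and use \eqref{chain}. By \eqref{sizes}, the remainders $\mathcal R_1$ and $\mathcal R_2$ contribute at most $C[F]\epsilon^{p+1}$ and $C[F]\epsilon^p\theta(s)$, respectively. This is \eqref{test1}. Then \eqref{test2} follows from Definition \ref{d:gsol}(2) and \eqref{sizes}.
\end{proof}

If $s_0\le s\le s_1-3$, then \eqref{slow} gives $\int_{B_{s+1}}|Lv|^p\ge(\frac12-e^{-2})\epsilon^p\ge\epsilon^p/3$. Taking $F(z)=z$ in \eqref{test2}, we obtain
\begin{equation}\label{flux}
\epsilon^p\lesssim|\mu(s)|\,|\Psi(s)|+\epsilon^p\theta(s)\qquad\text{for }s_0\le s\le s_1-3.
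\end{equation}

\subsection{The length of a block}
\begin{lem}\label{l:length}
We have $T\lesssim1$, and there is a constant $C_0$ such that $|\mu|\le C_0$ on $[s_0,s_1]$. Moreover,
\begin{equation}\label{WT}
W\lesssim T\lesssim W+\epsilon^{p'}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{sizes}, $|\Psi(s)|\lesssim\epsilon^{p-1}\theta(s)^{1/p'}$. Since also $\theta\lesssim\theta^{1/p'}$, inequality \eqref{flux} implies
\begin{equation}\label{hole}
\Big(\frac\epsilon{|\mu(s)|+\epsilon}\Big)^{p'}\lesssim\theta(s)\qquad\text{for }s_0\le s\le s_1-3.
\end{equation}
By \eqref{drift}, $|\mu(s)|+\epsilon\lesssim1+\epsilon(s-s_0)^{1/p'}$. Thus $\theta(s)\gtrsim(\epsilon^{-p'}+s-s_0)^{-1}$ on this interval. If $K>3$, integration and \eqref{theta} give $\log(1+(K-3)\epsilon^{p'})\lesssim1$. Hence $T\lesssim1$ in all cases, and \eqref{drift} bounds $\mu$ on the block.

Lemma \ref{l:cap} and $\Gamma\lesssim1$ show that $\Gamma(s)^{1/(p-1)}\lesssim(\epsilon/(|\mu(s)|+\epsilon))^{p'}$ for $s\ge s_0$. If $|\mu|+\epsilon\ge1/2$ on the whole block, this gives $W\lesssim T$. Otherwise $|\mu(s)-\mu(s_0)|\ge1/2$ at some point of the block, so $T\gtrsim1$ by \eqref{drift}, while $W\lesssim1$ by \eqref{hole} and \eqref{theta}. This proves the first inequality in \eqref{WT}.

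For the second, let $s_0+1\le s\le s_1-3$, and let $\phi$ compete in the infimum defining $\Gamma(s-1)$. Then $\eta_s(1-\phi)\in C_c^\infty(\Omega\cap B_s)$. Testing with constant vector multiples of this function gives $\Psi(s)=-\int\ba\,L(\eta_s\phi)$. The Friedrichs inequality on $B_{s-1}$ yields $\|L(\eta_s\phi)\|_p\lesssim\|\nabla^m\phi\|_p$, so
\[|\Psi(s)|\lesssim\epsilon^{p-1}\Gamma(s-1)^{1/p}.\]
By \eqref{flux}, $\Gamma(s-1)\gtrsim\epsilon^p$ whenever $\theta(s)$ is below a small constant. By \eqref{theta}, the remaining $s$ form a set of measure at most $C$. Hence $W\gtrsim(K-C)\epsilon^{p'}$.
\end{proof}

\section{Estimates for the mean across one block}
We keep the notation and normalization of Section 3, and set $\kappa=1/(3n)$.

\begin{thm}\label{t:block}
There are constants $c_1,C_1>0$ such that
\begin{equation}\label{block}
c_1W-C_1\epsilon^\kappa\le|\mu(s_0)|-|\mu(s_1)|\le C_1(W+\epsilon^\kappa).
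\end{equation}
\end{thm}

By Lemma \ref{l:length}, $W$ and $|\mu(s_1)|$ are bounded. It is therefore enough to prove \eqref{block} when $\epsilon$ is below a small constant, and we assume this throughout the section. Set $\delta=\epsilon^\kappa$, so that $\epsilon=\delta^{3n}$.

Given $s'\in[s_0,s_1]$, estimate \eqref{theta} provides a point $\sigma\in[s',s'+1/\epsilon]$ with $\theta(\sigma)\lesssim\epsilon$. By \eqref{drift},
\begin{equation}\label{good}
|\mu(s)-\mu(s')|\le C\epsilon^{1/p}\le\delta\qquad\text{for }s'\le s\le\sigma.
\end{equation}
We call $\sigma$ a \emph{good scale} for $s'$. For $z\in\R^N$ and $\ell>0$, the energy spent inside $B_\sigma$ at values near $z$ is
\[I_\sigma(z,\ell)=\int_{\{|v-z|\le\ell\}}\eta_\sigma|Lv|^p.\]

\subsection{The cost of moving the mean}
\begin{lem}\label{l:cross}
Let $\sigma$ be a good scale, let $\sigma\le t\le s_1$, and let $\delta\le\ell\le|\mu(t)-\mu(\sigma)|$. Then
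\[\ell^p\lesssim K^{p-1}\big(I_\sigma(\mu(t),\ell)+\delta^{-n}\epsilon^{p+1}\big).\]
\end{lem}

\begin{proof}
Fix a smooth function $\chi$ supported in the open unit ball of $\R^N$ with $\chi(0)=1$. Set $F(z)=\ell\chi((z-\mu(t))/\ell)$ and $w=\eta_\sigma F(v)$. Then $|DF|\lesssim1$, $[F]\lesssim\delta^{-m}$, and $F(\mu(\sigma))=0$. Since $\tau(\sigma)^p\lesssim\epsilon^{p+1}$, Lemma \ref{l:chain} gives
\[\|Lw\|_p^p\lesssim I_\sigma(\mu(t),\ell)+\delta^{-n}\epsilon^{p+1}.\]
Now $\mu_w(\sigma-1)=0$. On $S_{t+1}$ we have $w=F(v)$, so \eqref{poin} gives
\[|\mu_w(t+1)-\ell|\lesssim\langle|v-\mu(t)|\rangle_{B_t}\lesssim\epsilon.\]
Thus $\mu_w(t+1)\ge\ell/2$. Applying \eqref{drift} to $w$, we obtain $\ell^p\lesssim(K+2)^{p-1}\|Lw\|_p^p$. As $K\ge\log2$, the lemma follows.
\end{proof}

\subsection{The direction of motion}
The following lemma takes the place of the maximum principle. We write $[0,z]$ for the segment from $0$ to $z$ in $\R^N$.

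\begin{lem}\label{l:hull}
If $s_0\le s'\le t\le s_1$, then $\operatorname{dist}(\mu(t),[0,\mu(s')])\le4\delta$.
\end{lem}

\begin{proof}
Suppose not, and let $\sigma$ be a good scale for $s'$. By \eqref{good}, $t>\sigma$ and $\operatorname{dist}(\mu(t),[0,\mu(\sigma)])>3\delta$. Hence there is a unit vector $\nu$ such that
\[\nu\cdot\mu(t)\ge a+3\delta,\qquad\text{where }a=\max\{0,\nu\cdot\mu(\sigma)\}.\]
Consider the strictly convex function
\[h(z)=\nu\cdot z-a+\frac\delta{1+C_0}(1+|z|^2)^{1/2}.\]
It is at most $\delta$ at $0$ and at $\mu(\sigma)$, and it is at least $2\delta$ where $|z-\mu(t)|\le\delta$. Let $\Theta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Set $F=\Theta(h/\delta)\nabla h$. Then $F(0)=F(\mu(\sigma))=0$ and $[F]\lesssim\delta^{-m}$. The matrix
\[DF=\Theta(h/\delta)D^2h+\delta^{-1}\Theta'(h/\delta)\nabla h\otimes\nabla h\]
is symmetric and positive semidefinite, and its least eigenvalue is $\gtrsim\delta$ where $|z-\mu(t)|\le\delta$. By \eqref{test2},
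\[I_\sigma(\mu(t),\delta)\lesssim\delta^{-m-1}\epsilon^{p+1}\le\delta^{-n}\epsilon^{p+1}.\]
Lemma \ref{l:length} says that $K^{p-1}\lesssim\epsilon^{-p}$. So Lemma \ref{l:cross} with $\ell=\delta$ gives $\delta^p\lesssim\delta^{-n}\epsilon=\delta^{2n}$. Since $p\le n$, this is false for small $\epsilon$.
\end{proof}

\subsection{The distance traveled}
\begin{lem}\label{l:dist}
Let $d=\max_{s_0\le s\le s_1}|\mu(s)-\mu(s_0)|$. Then $d\lesssim T+\delta$ and $T\lesssim d+\delta$.
\end{lem}

\begin{proof}
Let $\sigma$ be a good scale for $s_0$, and write $z_0=\mu(\sigma)$. Then $1/2\le|z_0|\le2$. Apply \eqref{test1} at the scale $\sigma$ to the linear maps $F(z)=(z\cdot z_0)\nu$ with $|\nu|=1$. Together with \eqref{sizes}, this gives $|\Psi(\sigma)|\lesssim\epsilon^p$.

For $\ell\ge\delta$, set $h(z)=(\ell^2+|z-z_0|^2)^{1/2}$ and $F=\nabla h-\nabla h(0)$. Then $|F|\le2$ and $[F]\lesssim\delta^{-m}$. The least eigenvalue of $DF$ is $\ell^2/h^3$, which is $\gtrsim1/\ell$ where $|z-z_0|\le\ell$. By \eqref{test2},
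\begin{equation}\label{level}
I_\sigma(z_0,\ell)\lesssim\ell(\epsilon^p+\delta^{-m}\epsilon^{p+1})\lesssim\ell\epsilon^p.
\end{equation}

To prove the first inequality, we may assume $d\ge2\delta$. Let the maximum $d$ be attained at $t$. By \eqref{good}, $t>\sigma$ and $\ell:=|\mu(t)-z_0|\ge d-\delta\ge\delta$. We have $I_\sigma(\mu(t),\ell)\le I_\sigma(z_0,2\ell)$ and $\delta^{-n}\epsilon\le\ell$. Hence Lemma \ref{l:cross} and \eqref{level} give $\ell^p\lesssim K^{p-1}\ell\epsilon^p$, that is, $\ell\lesssim T$.

For the second inequality, let $\mathcal S$ be the set of $s\in[\sigma+1,s_1-3]$ with $\theta(s)\le\delta^2$. By \eqref{theta}, its measure is at least $K-C/\epsilon$. For $s\in\mathcal S$, set
\[H_s=\{x\in S_s:|v(x)-\mu(s)|\le\delta\}.\]
Chebyshev's inequality and \eqref{poin} give $\|L\eta_s\|_{L^p(S_s\setminus H_s)}\lesssim\tau(s)/\delta$. By \eqref{sizes},
\[|\Psi(s)|\lesssim\|\ba\|_{L^{p'}(H_s)}+\delta^{-1}\epsilon^p\theta(s)\le\|\ba\|_{L^{p'}(H_s)}+\delta\epsilon^p.\]
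Since $|\mu(s)|\le C_0$ and $\delta$ is small, \eqref{flux} forces $\|\ba\|_{L^{p'}(H_s)}\gtrsim\epsilon^p$. As $pp'=p+p'$, it follows that
\[\int_{H_s}(|Lv|^p+g^p)\gtrsim\epsilon^{p+p'}\qquad\text{for }s\in\mathcal S.\]
On $H_s$ we have $\eta_\sigma=1$ and $|v-z_0|\le d+2\delta$. Each point belongs to $S_s$ for a set of $s$ of measure at most one. Integrating over $\mathcal S$ and using \eqref{level}, we obtain
\[(K-C/\epsilon)\,\epsilon^{p+p'}\lesssim I_\sigma(z_0,d+2\delta)+\int_{B_\sigma}g^p\lesssim(d+\delta)\epsilon^p+\epsilon^{p+1}.\]
Thus $T\lesssim d+\delta+\epsilon^{p'-1}$, and $\epsilon^{p'-1}\le\delta$ because $p'-1=1/(p-1)>\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:block}]
Let the maximum $d$ be attained at $t$. By Lemma \ref{l:hull}, $|\mu(t)-\alpha\mu(s_0)|\le4\delta$ for some $\alpha\in[0,1]$. Hence $d\le(1-\alpha)|\mu(s_0)|+4\delta$ and
\[|\mu(t)|\le\alpha|\mu(s_0)|+4\delta\le|\mu(s_0)|-d+8\delta.\]
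Lemma \ref{l:hull}, now started at $t$, gives $|\mu(s_1)|\le|\mu(t)|+4\delta$. Therefore
\[d-12\delta\le|\mu(s_0)|-|\mu(s_1)|\le d.\]
By Lemma \ref{l:dist} and \eqref{WT}, $d\lesssim W+\delta$ and $W\lesssim d+\delta$. This proves \eqref{block}.
\end{proof}

\section{Proof of Theorem \ref{t:main1}}
We first sum Theorem \ref{t:block} over consecutive blocks. No normalization of $M$ is assumed from now on.

\begin{lem}\label{l:iter}
There is $c>0$ with the following property. Let $s\ge0$ and let $v\ne0$ be a $g$-solution in $B_s$. Then
\begin{equation}\label{upper}
M(t)\lesssim M(s)\exp\Big(-c\int_s^t\Gamma^{\frac1{p-1}}\Big)\qquad\text{for }t\ge s,
\end{equation}
and
\begin{equation}\label{lower}
\limsup_{t\to\infty}|\mu(t)|\ge|\mu(s)|-CM(s)\int_s^\infty\Gamma^{\frac1{p-1}}-CM(s)^{1-\kappa}\E(s)^{\kappa/p}.
\end{equation}
\end{lem}

\begin{proof}
Let $s=s_0<s_1<\cdots$ be the endpoints of consecutive blocks, so that $\E(s_j)=2^{-j}\E(s)$ and $s_j\to\infty$. Let $W_j$ be the integral of $\Gamma^{1/(p-1)}$ over $[s_j,s_{j+1}]$, and set $b_j=|\mu(s_j)|$.

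Fix $j$, normalize $M(s_j)=1$ for the moment, and set $\epsilon=\E(s_j)^{1/p}$. We claim that
\[b_{j+1}^\kappa\le b_j^\kappa-\kappa c_1W_j+C\epsilon^\kappa.\]
If $\epsilon\le1/2$, then $1/2\le b_j\le1$, and the claim follows from \eqref{block} and the concavity inequality $b_{j+1}^\kappa\le b_j^\kappa+\kappa b_j^{\kappa-1}(b_{j+1}-b_j)$. If $\epsilon>1/2$, it holds because $b_{j+1}$ and $W_j$ are bounded. Choose $C_2\ge1$ with $C_2(1-2^{-\kappa/p})\ge C$, and set
\[\Xi_i=b_i^\kappa+C_2\,\E(s_i)^{\kappa/p}.\]
Then $\Xi_{j+1}\le\Xi_j-\kappa c_1W_j$ and $\Xi_j\le1+C_2$. Hence $\Xi_{j+1}\le\Xi_je^{-c_2W_j}$ with $c_2=\kappa c_1/(1+C_2)$. This inequality is homogeneous, so it holds without the normalization. Since $\Xi_j$ is comparable to $M(s_j)^\kappa$, we obtain \eqref{upper} at the points $t=s_j$. For $s_j\le t\le s_{j+1}$, Lemma \ref{l:length} gives $M(t)\lesssim M(s_j)$ and $W_j\lesssim1$, so \eqref{upper} holds for all $t$.

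The homogeneous form of the second inequality in \eqref{block} is
\[b_j-b_{j+1}\le C_1\big(M(s_j)W_j+M(s_j)^{1-\kappa}\E(s_j)^{\kappa/p}\big).\]
We use $M(s_j)\lesssim M(s)$ and $\E(s_j)=2^{-j}\E(s)$ and sum over $j$. This gives \eqref{lower}.
\end{proof}

Now let $u$ solve \eqref{DP}, and set $v=u-\psi$. We may assume $v\ne0$. A dilation preserves the constants in \eqref{A1}, condition \eqref{A2}, and both sides of \eqref{modulus}, so we may also assume $R=1/2$. By Lemma \ref{l:gsol}, $v$ is a $g$-solution in every ball of radius at most $1$, for a number $g\lesssim G$. Testing with $v$ in $B(x_0,1)$ gives $\|Lv\|_p\lesssim g$.

We indicate the center by a superscript. Since $\mu^{x_0}(-1)=0$, estimate \eqref{drift} gives $M^{x_0}(0)\lesssim G$. Write $r=e^{-s}/2$ with $s\ge0$. By \eqref{upper},
\[M^{x_0}(s)\lesssim G\exp\Big(-c\int_r^R\gamma(x_0,t)^{\frac1{p-1}}\,\frac{dt}t\Big).\]
Let $y\in B(x_0,r)$ be a Lebesgue point of $v$. Then $B^y_{s+1}\subseteq B^{x_0}_s$ and $\omega^y_{s+1}\lesssim\omega^{x_0}_s$, so \eqref{poin} gives $M^y(s+1)\lesssim M^{x_0}(s)$. Applying \eqref{upper} once more, now with center $y$, we conclude that
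\[|v(y)|=\lim_{t\to\infty}|\mu^y(t)|\lesssim M^y(s+1)\lesssim M^{x_0}(s).\]
This is \eqref{modulus}. \qed

\section{Proof of Theorem \ref{t:main}}
Theorem \ref{t:main1} shows that (1) implies (2), and (2) contains (3) and (4). Suppose that (1) fails, and take $x_0$ as the origin. Then $\int_0^\infty\Gamma^{1/(p-1)}<\infty$. We show that (3) and (4) fail.

By \eqref{lower}, there are $\epsilon_1>0$ and $t_1\ge0$, the latter depending on $\Omega$ and $x_0$, with the following property. Suppose that
\begin{equation}\label{seed}
t\ge t_1,\qquad v\text{ is a $0$-solution in }B_t,\qquad E_v(t)^{1/p}<\epsilon_1|\mu_v(t)|.
\end{equation}
Then $\limsup_{\sigma\to\infty}|\mu_v(\sigma)|>0$. Since $v$ vanishes outside $\Omega$, the norms $\|v\|_{L^\infty(\Omega\cap B(0,r))}$ then do not tend to $0$. So it suffices to find solutions for which $v=u-\psi$ satisfies \eqref{seed}.

Convergence of the integral implies $\liminf_{s\to\infty}s^{p-1}\Gamma(s)=0$. Hence there is a sequence of $s\to\infty$, and for each of them a function $\phi$ competing in the infimum defining $\Gamma(s)$, such that
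\begin{equation}\label{small}
s^{1/p'}\|\nabla^m\phi\|_p\to0.
\end{equation}
Below, $s$ runs through this sequence. Note that $\phi=1$ near $\overline{B_{s+1}}\setminus\Omega$. Fix a unit vector $\nu\in\R^N$.

\subsection{Failure of (4)}
Let $u$ be a solution with $f=0$ and $\psi=\eta_{s+1}\nu$, extended by $\psi$ outside $\Omega$. Since $\psi-\phi\psi\in C_c^\infty(\Omega)$, we may test \eqref{DP} with $u-\phi\psi$. Also $Lu=L(\phi\psi)$ almost everywhere outside $\Omega$. Therefore
\[\|Lu\|_{L^p(\R^n)}\lesssim\|L(\phi\psi)\|_p\lesssim\|\nabla^m\phi\|_p.\]
The support of $u$ lies in a ball independent of $s$, so \eqref{drift} and \eqref{small} give $\mu_u(2s)\to0$. For $s\ge2$ we have $\psi=\nu$ on $B_{2s}$. Hence $v=u-\psi$ is a $0$-solution in $B_{2s}$ by Lemma \ref{l:gsol}, and $|\mu_v(2s)|\to1$. Finally, $\omega_{2s}\le e^{2-s}$ on the support of $L\psi$, so
\[E_v(2s)\lesssim\|Lu\|_p^p+e^{-s}\to0.\]
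Thus \eqref{seed} holds with $t=2s$ when $s$ is large.

\subsection{Failure of (3)}
Let $k\ge1$ be a large number, and set
\[\zeta=\frac1k\int_{s+1}^{s+1+k}\eta_\sigma\,d\sigma,\qquad t=s+k+2.\]
Then $\zeta\in C_c^\infty(B_{s+1})$, $\zeta=1$ on $B_t$, and $|L\zeta|\lesssim k^{-1}|x|^{-m}$. Hence $\|L\zeta\|_p\lesssim k^{-1/p'}$. By the Friedrichs inequality on $B_s$ and scaling,
\[\|L(\zeta\phi)\|_p+\langle|\phi|\rangle_{S_t}\le C(k)\|\nabla^m\phi\|_p.\]
We take $s\ge t_1$ so large, depending on $k$, that the right side is less than $\min\{k^{-1/p'},1/6\}$. Then $\varphi=\zeta(1-\phi)$ belongs to $C_c^\infty(\Omega)$ and satisfies $\|L\varphi\|_p\lesssim k^{-1/p'}$. Moreover $|S_t\setminus\Omega|\le|S_t|/6$. So there is $f_0\in C_c^\infty(\Omega\cap S_t)$ with $0\le f_0\le3/|S_t|$ and $\int f_0=1$. It satisfies $\int f_0\varphi\ge1/2$.

Let $u$ be a solution with $\psi=0$ and $f=f_0\nu$, and set $X=\|Lu\|_p$. Testing with $\varphi\nu$ gives $1\lesssim X^{p-1}k^{-1/p'}$, so $X$ is large when $k$ is large. Testing with $u$, and using \eqref{poin} and \eqref{drift}, we get
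\[\lambda X^p\le\int f\cdot u\le|\mu_u(t)|+3\langle|u-\mu_u(t)|\rangle_{S_t}\le|\mu_u(t+1)|+CX.\]
Since $p>1$, for large $k$ we have $E_u(t+1)^{1/p}\le X<\epsilon_1|\mu_u(t+1)|$. As $f$ vanishes on $B_{t+1}$, the map $u$ is a $0$-solution there. Thus \eqref{seed} holds at $t+1$, and Theorem \ref{t:main} follows. \qed

\section{An application to the Kellogg property}
When $mp=n$, a set $Z\subseteq\R^n$ is called $(m,p)$-thin at $x$ if
\[\int_0^1C_{m,p}(Z\cap B(x,r))^{\frac1{p-1}}\,\frac{dr}r<\infty.\]
Hedberg and Wolff \cite{HW} proved that the points of $Z$ at which $Z$ is $(m,p)$-thin form a set of zero $C_{m,p}$-capacity. Theorem \ref{t:main} turns this into a statement about the Dirichlet problem.

\begin{co}
There is a set $Y\subseteq\partial\Omega$ with $C_{m,p}(Y)=0$, depending only on $\Omega$ and $m$, such that every point of $\partial\Omega\setminus Y$ is regular for every problem \eqref{DP} satisfying \eqref{A1}--\eqref{A3}.
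\end{co}

\begin{proof}
Let $Y$ be the set of boundary points at which statement (1) of Theorem \ref{t:main} fails. For $r\le1$, a function $\phi$ competing in \eqref{cap} satisfies $\|\phi\|_{W^{m,p}}\lesssim\|\nabla^m\phi\|_p$. Hence $C_{m,p}(B(x,r)\setminus\Omega)\lesssim\gamma(x,r)$. So $Z=\R^n\setminus\Omega$ is $(m,p)$-thin at each point of $Y\subseteq Z$.
\end{proof}

\section{Directions for generalization}
\paragraph{1} We have not settled the Wiener criterion for the $p$-Laplace system with $p<n$. Lemma \ref{l:sob} uses the scale invariance of the energy, and without it the energy no longer controls the motion of the means as in \eqref{drift}. The examples of \cite{Li} concern higher order equations and do not rule out a positive answer for this system.

\vskip 5pt
\paragraph{2} Condition \eqref{A2} enters through \eqref{test2}, and it is what makes the mean move toward the origin in Lemma \ref{l:hull}. For a general monotone system the mean may be able to spiral. It is natural to ask which conditions weaker than \eqref{A2} still give Theorem \ref{t:main}.

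\vskip 5pt
\paragraph{3} For a single equation of second order, the criterion comes with two-sided Wolff potential estimates for solutions with nonnegative measure data \cite{KM}. Theorem \ref{t:block} suggests looking for such estimates when $m\ge2$ and $mp=n$. Our proof does not give them, because its errors are measured by the energy, which the mass of the measure does not control.

\end{document}
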